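\documentclass[fleqn]{amsart}

\usepackage{amsfonts,amssymb}
\usepackage{a4wide}
\usepackage[utf8]{inputenc}

\newtheorem{thmalpha}{Theorem}
\renewcommand{\thethmalpha}{\Alph{thmalpha}}

\swapnumbers
\newtheorem{thm}[subsubsection]{Theorem}
\newtheorem{prop}[subsubsection]{Proposition}
\newtheorem{lem}[subsubsection]{Lemma}
\newtheorem{cor}[subsubsection]{Corollary}

\theoremstyle{definition}
\newtheorem*{rem}{\sc Remark}
\newtheorem*{pf}{\sc Proof}
\newtheorem*{ex}{\sc Example}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Lb}{\mathbb{L}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Kos}{\mathcal{K}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\Sym}{\mathrm{Sym}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ho}{\mathrm{H}}
\newcommand{\cqfd}{\ \hfill $\square$}

\title{Anick's conjecture on elliptic approximations of finite complexes}
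\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Anick's conjecture that a simply connected finite CW complex is the $m$-skeleton of a rationally elliptic finite complex, for every $m$ at least equal to its dimension. The proof uses a filtration to compare a resolution with the Koszul resolution of a trivial algebra, followed by an induction which alternates between algebras and modules. Can the approximation always be built with odd spheres alone? We show that it cannot.
\end{abstract}

\maketitle

\section*{Introduction}

A simply connected space is \emph{(rationally) elliptic} when its rational homotopy and its rational cohomology are both finite dimensional. Using the minimal models of Sullivan \cite{Sullivan}, Halperin \cite{Halperin} showed that this is a severe condition. For instance, the cohomology of such a space satisfies Poincaré duality and its Euler characteristic is non-negative. Anick conjectured that, nevertheless, ellipticity imposes no condition in any bounded range of dimensions: every simply connected finite complex should be a skeleton, of any prescribed dimension, of an elliptic complex. We refer to \cite{JM, FJM} for this conjecture and its equivalent forms. It should not be confused with Anick's conjecture on decompositions of loop spaces.\\

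In terms of models, one starts with a minimal Sullivan algebra on finitely many generators. One has to make its cohomology finite dimensional by adding finitely many generators of large degree. When the even generators are cocycles, it is enough to kill their powers. In general there may be no cocycle with leading term $y^N$, and one is led to add new even generators, which raise the same problem again. Jessup and Murillo \cite{JM} solved the problem for a restricted class of spaces, with odd generators only. Félix, Jessup and Murillo \cite{FJM} solved it for spaces with decomposable Postnikov invariants. To our knowledge, the general case has remained open. We settle it here.

\begin{thmalpha}\label{A}
Let $K$ be a simply connected finite CW complex and let $m \geq \dim K$. There is a simply connected, rationally elliptic, finite CW complex whose $m$-skeleton is $K$.
\end{thmalpha}

This follows from the next statement, which also gives the dual form of the conjecture: every simply connected rational Postnikov piece of finite type is the base of a fibration with elliptic total space and with an elliptic fibre of arbitrarily large connectivity.

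\begin{thmalpha}\label{B}
Let $(\Lambda V, d)$ be a minimal Sullivan algebra over $\Q$, with $V = V^{\geq 2}$ finite dimensional, and let $N$ be an integer. Then $(\Lambda V, d)$ is a subalgebra of a minimal Sullivan algebra $(\Lambda V \otimes \Lambda W, d)$ with finite dimensional cohomology, where $W$ is finite dimensional and concentrated in degrees $\geq N$.
\end{thmalpha}

One step of our proof resembles a method which Millès \cite{Milles} applied to André-Quillen cohomology. He filters the cotangent complex of an algebra so that, under a Poincaré-Birkhoff-Witt hypothesis, the associated graded only sees the trivial structure on the underlying space. The trivial case is then computed once and for all by Koszul duality. We consider an algebra $S$, the \emph{scroll}, attached to an elliptic algebra $B$. It is a quotient of a second elliptic algebra, which parametrizes polynomial curves in $B$. A filtration removes the differential of $B$, and what is left is a computation on the projective line. It shows that the resolution of $S$ has the same fibre as the Koszul resolution of a trivial algebra, namely the cochain algebra of a free Lie algebra.\\

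In a free Lie algebra, a non-zero odd element has a non-zero square. Hence the generators in an even resolution degree $n$ are made nilpotent by the generators in resolution degree $2n+1$. We cannot simply add the latter, since we would also have to add the even generators which lie in between. However, the part of the resolution between $n+2$ and $2n+1$ is linear: it is a module, and its length is smaller than $n$. We show that the problem for this module can be solved with the resolution of a new scroll, cut at $n-2$ instead of $n$. This drop is what makes the process stop.\\

The construction adds even generators. Our last result says that it has to, so that fibrations by odd spheres, as in \cite{JM}, cannot give the conjecture.

\begin{thmalpha}\label{C}
Let $P = \Lambda(a_1, a_2, a_3, z_{12}, z_{13}, z_{23}, y)$, with $|a_i| = 2$, $|z_{ij}| = 3$, $|y| = 4$ and
$$da_i = 0, \qquad dz_{ij} = a_ia_j, \qquad dy = a_1z_{23} + a_2z_{13} - 2a_3z_{12}.$$
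Every simply connected minimal Sullivan algebra $P \otimes \Lambda W$ extending $P$, with $W$ finite dimensional and concentrated in odd degrees, has infinite dimensional cohomology.
\end{thmalpha}

Several of our tools are classical. The lower grading is the one of the bigraded models of Halperin and Stasheff \cite{HS}. The recognition of trivial algebras is Golod's argument with Massey operations \cite{Golod}. The syzygies of a scroll are those of Eagon and Northcott \cite{EN}, and we compute them by the geometric technique explained in \cite{Weyman}. The algebra of polynomial curves is a Weil restriction, close to Haefliger's model of a space of sections \cite{Haefliger}. The triangular matrices of Section \ref{general} are a form of May's matric Massey products \cite{May}.\\

After fixing the notation, we give in Section 1 the filtration argument and a criterion for a resolution to be governed by a free Lie algebra. In Section 2, we introduce the algebra of polynomial curves and check the criterion for the scroll. Section 3 contains the induction. Theorems \ref{A} and \ref{B} are proved in Section 4, and Theorem \ref{C} in Section 5.

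\tableofcontents

\section*{Notation and preliminaries}

The ground field is $\Q$. An \emph{algebra} is a graded commutative cochain algebra $A$ with $A^0 = \Q$. Its augmentation ideal is $A^+$ and the degree of $a$ is $|a|$. The free graded commutative algebra on $X$ is $\Lambda X$, and $\Lambda^p X$ is its part of word length $p$. Our reference for Sullivan algebras is \cite{FHT}.

\subsection{Minimal algebras and extensions}\label{extensions}

A \emph{minimal algebra} is an algebra $(\Lambda X, d)$ with $X = X^{\geq 2}$ of finite type and $dX \subset \Lambda^{\geq 2}X$. It is \emph{finite} when $\dim X < \infty$. An \emph{extension} of a minimal algebra $B$ is a minimal algebra $B \otimes \Lambda W$ in which $B$ is a cochain subalgebra. Its \emph{fibre} is $\Q \otimes_B (B \otimes \Lambda W) = (\Lambda W, \bar d)$.

We use two elementary facts. First, if $B \rightarrow B'$ is a morphism of minimal algebras, then $B' \otimes_B (B \otimes \Lambda W) = B' \otimes \Lambda W$ is an extension of $B'$. Second, a morphism of minimal algebras $B \rightarrow E$ which is injective on indecomposables makes $E$ an extension $B \otimes \Lambda W$, where $W$ is any space of generators complementary to the image.

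A \emph{minimal $B$-module} is a dg module $M = B \otimes Y$ with $\dim Y < \infty$ and $dY \subset B^+ \otimes Y$. Filtering $Y$ by the degree shows that $M$ is semi-free. When $Y = Y^{\geq 2}$, the algebra $\Sym_B M = B \otimes \Lambda Y$ is an extension of $B$.

\subsection{Points and elliptic algebras}

A \emph{point} of an algebra $A$ is a homomorphism of ungraded $\Q$-algebras $p : A \rightarrow \C$ such that $p \circ d = 0$. It vanishes on the elements of odd degree. It is \emph{trivial} when $p(A^+) = 0$. The points of $\Lambda X$ are the complex zeros of the graded ideal $I \subset \Lambda X^{\mathrm{even}}$ generated by the classes of $dX^{\mathrm{odd}}$ modulo the odd generators.

\begin{thm}[Halperin \cite{Halperin}, see Section 32 of \cite{FHT}]\label{Halperin}
A finite minimal algebra $\Lambda X$ has finite dimensional cohomology if and only if $\Lambda X^{\mathrm{even}}/I$ is finite dimensional, that is, if and only if its only point is the trivial one.
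\end{thm}

We call such an algebra \emph{elliptic}. In the sequel, ellipticity is always checked on points.

\subsection{Additional gradings}

Until the end of Section \ref{bigraded}, algebras and modules carry, besides the degree, a \emph{lower degree} $h \in \Z$ and a \emph{weight} $\tau \in \Z^r$, for some $r \geq 0$. Both are additive on products, we have $h(a) \equiv |a| \pmod 2$, and the differential lowers $h$ by one and preserves $\tau$. Elements, bases and morphisms are homogeneous unless otherwise stated. The usual constructions of absolute and relative minimal models, and the proof of their uniqueness (Sections 12 and 14 of \cite{FHT}), only involve choices of complements and of primitives. We make these choices homogeneously.

A graded space is \emph{positive} when it is spanned by elements $x$ with
$$|x| \geq 2, \qquad h(x) \geq 0, \qquad \tau(x) \in \N^r.$$
A \emph{positive algebra} is a minimal algebra on a positive space. We write $X_n$ for the part of lower degree $n$. In a positive algebra, $dX_n$ only involves the generators of $X_{<n}$.

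We shall often append a coordinate to the weight. When the last coordinate is called $t$, we write $A^{(j)}$ for the part of $A$ on which $t = j$.

\subsection{The Koszul resolution of a trivial algebra}

Let $H$ be a positive space which is finite dimensional in each degree and in each lower degree. The \emph{trivial algebra} $\Q \ltimes H$ has zero differential and $H \cdot H = 0$. By the Koszul duality between commutative algebras and Lie algebras \cite{Quillen} (see Section 24 of \cite{FHT}), its minimal model is the cochain algebra
$$\Kos(H) := C^*(\Lb) = (\Lambda V, d)$$
of the free graded Lie algebra $\Lb$ on the desuspension of the dual of $H$. The space $V$ is dual to the suspension of $\Lb$, and $d$ is quadratic and dual to the bracket. The bracket length gives a decomposition $V = \bigoplus_{m \geq 1} V^{\langle m \rangle}$ with
$$V^{\langle 1 \rangle} = H \cong \Ho^+(\Kos(H)) \qquad \textrm{and} \qquad dV^{\langle m \rangle} \subset \sum_{0<i<m} V^{\langle i \rangle} \cdot V^{\langle m-i \rangle}.$$
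The quantities $|v| - 1$, $h(v) + 1$ and $\tau(v)$ are additive for the bracket. Hence $V$ is positive and each $V_n$ is finite dimensional.

\begin{lem}\label{squares}
Let $n \geq 0$ be even and let $p : \Kos(H) \rightarrow \C$ be a homomorphism of ungraded algebras which vanishes on $V_j$ for $j \neq n$. If $p(dV_{2n+1}) = 0$, then $p(V_n) = 0$.
\end{lem}

\begin{pf}
The restriction of $p$ to $V_n$ is an element $\lambda \in \Lb \otimes \C$, all of whose components have odd degree. The bracket $[\lambda, \lambda]$ lies in the part of $\Lb \otimes \C$ dual to $V_{2n+1}$. Up to a non-zero constant, it is the linear form $v \mapsto p(dv)$. Thus $2\lambda^2 = [\lambda, \lambda] = 0$ in the enveloping algebra of $\Lb \otimes \C$. This is a tensor algebra, which has no zero divisors, so $\lambda = 0$.
\cqfd
\end{pf}

\section{Reduction to the trivial structure}

In this section, we compare the fibre of a resolution with a Koszul complex, which does not depend on the differentials. We obtain two families of resolutions whose fibre is of the form $\Kos(H)$.

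\subsection{The filtration by length}\label{setting}

Let $B = \Lambda X$ be a finite minimal algebra. Let $S = B/J$, where $J \subset \Lambda^{\geq 2}X$ is a differential ideal which is homogeneous for the word length. We denote by $S^{[p]}$ the image of $\Lambda^p X$, so that $S^{[1]} = X$. Let $\bar X$ be a copy of $X$, with $|\bar x| = |x| - 1$, $h(\bar x) = h(x) + 1$ and $\tau(\bar x) = \tau(x)$.

An element of $S^{[p]} \otimes \Lambda^q \bar X$ has \emph{inner length} $p$ and \emph{total length} $p + q$. We put $F^p := S^{[\geq p]} \otimes \Lambda \bar X$. The \emph{Koszul differential} $\kappa$ is the derivation of $S \otimes \Lambda \bar X$ which is zero on $S$ and sends $\bar x$ to $x$. It raises the inner length by one and preserves the total length. We say that $S$ is \emph{linear} over $B$ when the homology of $\kappa$ vanishes in inner lengths $\geq 2$. This condition only depends on the underlying graded algebras. It holds for $S = B$, where the homology of $\kappa$ is $\Q$.

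An algebra differential $d$ on $S \otimes \Lambda \bar X$ is \emph{admissible} when it extends the differential of $S$ and when each $d\bar x - x$ lies in $F^1$ and has total length $\geq 2$. In this case, $d - \kappa$ strictly raises both lengths.

\begin{lem}\label{filtration}
Assume that $S$ is linear over $B$ and that $d$ is admissible.
\begin{itemize}
\item[(1)] Every cocycle in $F^2$ is the coboundary of an element of $F^1$ of total length $\geq 2$.
\item[(2)] Every cocycle of positive degree lies in $F^1$.
\end{itemize}
\end{lem}

\begin{pf}
(1) Let $z \in F^2$ be a non-zero cocycle and let $z_\ell$ be its component of lowest total length $\ell \geq 2$. Then $\kappa z_\ell = 0$. By linearity, $z_\ell = \kappa u$ with $u \in F^1$ of total length $\ell$. The cocycle $z - du$ lies in $F^2$ and has total length $> \ell$. The total length is bounded by the degree, so we reach $0$ after finitely many steps.

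(2) Write a cocycle of positive degree as $z = z' + z''$, with $z' \in \Lambda^+ \bar X$ and $z'' \in F^1$. Suppose that $z' \neq 0$ and let $z'_\ell$ be its component of lowest length. The component of $dz$ of inner length $1$ and total length $\ell$ is $\kappa z'_\ell$. But $\kappa : \Lambda^\ell \bar X \rightarrow X \otimes \Lambda^{\ell - 1}\bar X$ is injective by Euler's formula, which is a contradiction.
\cqfd
\end{pf}

The next lemma gives the usual model of the path fibration, in the form we need. Like the previous one, it does not use the additional gradings.

\begin{lem}\label{closure}
For every finite minimal algebra $B = \Lambda X$, there is an admissible differential on $\bar B := B \otimes \Lambda \bar X$, and $\Ho(\bar B) = \Q$.
\end{lem}

\begin{pf}
Order a basis of $X$ by increasing degree, and assume that the differential is defined on the subalgebra built on the generators which precede $x$. There, $dx$ is a cocycle in $F^2$. Lemma \ref{filtration} gives $\xi \in F^1$ of total length $\geq 2$ with $d\xi = dx$, and we set $d\bar x := x - \xi$. The filtration by total length is finite in each degree and its associated graded complex is $(\bar B, \kappa)$. So $\Ho(\bar B) = \Q$.
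\cqfd
\end{pf}

\subsection{Golod extensions}

Let $B$ be a finite positive algebra. By analogy with local algebra, we call \emph{Golod extension} of $B$ an extension $B \otimes \Lambda V$ whose fibre is equal to $\Kos(H)$ for some $H$. In particular, $V$ is positive and each $V_n$ is finite dimensional.

\begin{prop}\label{golod}
Let $B$ be a finite positive algebra and let $S = B/J$ be linear over $B$. The projection $B \rightarrow S$ extends to a surjective quasi-isomorphism $\pi : B \otimes \Lambda V \rightarrow S$, whose source is a Golod extension. If $J^{(0)} = 0$ for a coordinate $t$ of the weight, then $t \geq 1$ on $V$.
\end{prop}

\begin{pf}
Let $\pi : B \otimes \Lambda V \rightarrow S$ be a minimal relative Sullivan model of the projection. Put $\Phi := S \otimes_B \bar B = S \otimes \Lambda \bar X$. Its differential is admissible. Since $B \otimes \Lambda V$ and $\bar B$ are semi-free over $B$, we have quasi-isomorphisms
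$$(\Lambda V, \bar d) \longleftarrow (B \otimes \Lambda V) \otimes_B \bar B \longrightarrow \Phi.$$
So $(\Lambda V, \bar d)$ is the minimal model of $\Phi$.

Let $H := \Ho^+(\Phi)$. By Lemma \ref{filtration}, it is a subquotient of $F^1/F^2 = X \otimes \Lambda \bar X$. The elements of $\bar X$ have degree $\geq 1$ and lower degree $\geq 1$. Hence $H$ is positive, and finite dimensional in each degree and in each lower degree.

We define a morphism $\Kos(H) \rightarrow \Phi$ which sends all the generators into $F^1$, by induction on the bracket length. We send $H$ to representing cocycles, which lie in $F^1$. The differential of any further generator is quadratic in the previous ones. Its image is therefore a cocycle in $F^2$, which has a primitive in $F^1$. The morphism obtained is a quasi-isomorphism by construction. By uniqueness of minimal models, $(\Lambda V, \bar d) \cong \Kos(H)$, and we choose the space $V$ accordingly.

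It remains to see that $B \otimes \Lambda V$ is minimal. The linear part $x$ of $dv$ lies in $X$. We have $x \equiv \pi(dv) = d\pi(v) \equiv 0$ modulo $S^{[\geq 2]}$, so $x = 0$. Finally, if $J^{(0)} = 0$, then $\Phi^{(0)} = \bar B^{(0)}$ has cohomology $\Q$. Thus $t \geq 1$ on $H$, and so on $V$.
\cqfd
\end{pf}

\begin{prop}\label{abelian}
Let $B$ be a finite positive algebra and let $M = B \otimes Y$ be a minimal module with $Y$ positive. Append to the weight a coordinate $t$, equal to $0$ on $B$ and to $1$ on $M$. There is a Golod extension $B \otimes \Lambda V$ with $t \geq 1$ on $V$ and $B \otimes \Lambda V^{(1)} = \Sym_B M$.
\end{prop}

\begin{pf}
Let $B \otimes \Lambda V \rightarrow B \ltimes M$ be a minimal relative model of the inclusion of $B$ in its square-zero extension by $M$. Both sides are semi-free over $B$, so $(\Lambda V, \bar d) \rightarrow \Q \ltimes Y$ is a quasi-isomorphism. Hence $(\Lambda V, \bar d) \cong \Kos(Y)$ and $t \geq 1$ on $V$. In particular, $dV$ has no linear term in $B$, and the algebra is minimal. The map $B \otimes V^{(1)} \rightarrow M$ is an isomorphism modulo $B^+$, so it is an isomorphism. We use it to identify $V^{(1)}$ with $Y$.
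\cqfd
\end{pf}

\section{Polynomial curves and the scroll}

We introduce a construction which preserves ellipticity and produces a derivation. It will be used twice in the next section. We then attach to every finite positive algebra a linear quotient whose part of weight one is the augmentation ideal.

\subsection{The algebra of polynomial curves}

Let $A = \Lambda X$ be a finite positive algebra. Let $q$ be an integral grading of $A$ which is a linear combination of the given ones, is preserved by $d$, and is non-negative on $X$. Choose a basis of $X$. We denote by $J_qA$ the free graded commutative algebra on generators $x_i$, for $x$ in the basis and $0 \leq i \leq q(x)$. The generator $x_i$ has the same degree, lower degree and weight as $x$. We call $i$ its \emph{index}, and we extend the index additively.

Let $\sigma$ be a variable of degree $0$. The formula $x(\sigma) := \sum_i x_i \sigma^i$ extends to a morphism of graded algebras
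$$A \rightarrow (J_qA)[\sigma], \qquad a \mapsto a(\sigma) = \sum_i a_i \sigma^i,$$
and $a_i = 0$ for $i > q(a)$. We define a derivation of $J_qA$ by $d(x_i) := (dx)_i$. Since $q(dx) = q(x)$, the map $a \mapsto a(\sigma)$ commutes with $d$, and it follows that $d^2 = 0$. The differential preserves the index. Identifying $x$ with $x_0$, we see that $J_qA$ is a finite positive extension of $A$.

\begin{lem}\label{curves}
\begin{itemize}
\item[]
\item[(1)] If $A$ is elliptic, then $J_qA$ is elliptic.
\item[(2)] The derivation $\theta$ of $J_qA$ given by $\theta x_0 := 0$ and $\theta x_i := (q(x) - i + 1)\, x_{i-1}$ commutes with $d$. It vanishes on $A$, and $\theta a_1 = q(a)\, a$ for all $a \in A$.
\end{itemize}
\end{lem}

\begin{pf}
(1) Let $p$ be a point of $J_qA$. For every $s \in \C$, the map $a \mapsto \sum_i p(a_i)s^i$ is a point of $A$, so it is trivial. The polynomials $\sum_i p(x_i)s^i$ therefore vanish identically.

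(2) We have $\theta(a(\sigma)) = \sigma\,(q(a) - \sigma \partial_\sigma)\, a(\sigma)$ when $a$ is a generator. Both sides obey the Leibniz rule, so this holds for all $a$. Applying it to $a = x$ and to $a = dx$ gives $d\theta = \theta d$. The coefficient of $\sigma$ gives the last formula.
\cqfd
\end{pf}

\subsection{The scroll}\label{scrolldef}

Let $B = \Lambda X$ be a finite positive algebra. The grading
$$\omega(b) := \tfrac{1}{2}\left(|b| + h(b)\right)$$
is integral, is preserved by $d$, and is $\geq 1$ on $X$. Let $T$ be a variable with $|T| = h(T) = 0$, $\tau(T) = 0$ and $dT = 0$. The \emph{scroll} of $B$ is the subalgebra
$$S := \mathrm{span}\{\, bT^i \ ;\ b \in B,\ 0 \leq i \leq \omega(b) \,\} \subset B[T].$$
We append to the weight a coordinate $t$, which is the exponent of $T$ in $S$ and the index in $J_\omega B$. Then
$$S^{(0)} = B = (J_\omega B)^{(0)} \qquad \textrm{and} \qquad S^{(1)} = B^+ T.$$
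The map $b \mapsto b\,(1 + T\sigma)^{\omega(b)}$ from $B$ to $S[\sigma]$ is multiplicative and commutes with $d$. Its coefficients define a morphism of algebras
$$J_\omega B \rightarrow S, \qquad x_i \mapsto \binom{\omega(x)}{i}\, xT^i.$$
This morphism preserves the word length, is bijective in word length $1$, and is surjective. So we are in the situation of Section \ref{setting}.

\begin{prop}\label{scroll}
The scroll $S$ is linear over $J_\omega B$. Consequently, there is a Golod extension $J_\omega B \otimes \Lambda V$, with $t \geq 1$ on $V$, and a surjective quasi-isomorphism $\pi : J_\omega B \otimes \Lambda V \rightarrow S$ which extends the morphism above.
\end{prop}

\begin{pf}
Consider the graded vector bundle $\mathcal{E} := \bigoplus_x \Q x \otimes \Oc(\omega(x))$ on $\Pb^1$, where $x$ runs through the basis of $X$. Then $S^{[p]} = \Ho^0(\Pb^1, \Lambda^p \mathcal{E})$. Put $U := S^{[1]}$. The evaluation map $\bar U \otimes \Oc \rightarrow \mathcal{E}$ is surjective. Its kernel $\mathcal{R}$ is a direct sum of copies of $\Oc(-1)$, because of the exact sequences
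$$0 \rightarrow \Oc(-1)^{\oplus e} \rightarrow \Ho^0(\Pb^1, \Oc(e)) \otimes \Oc \rightarrow \Oc(e) \rightarrow 0.$$
Locally, the two-term complex $\bar U \otimes \Oc \rightarrow \mathcal{E}$ is the direct sum of $\mathcal{R}$ and of a contractible complex. So its $\ell$-th graded symmetric power gives an exact sequence
$$0 \rightarrow \Lambda^\ell \mathcal{R} \rightarrow \Oc \otimes \Lambda^\ell \bar U \rightarrow \mathcal{E} \otimes \Lambda^{\ell - 1} \bar U \rightarrow \cdots \rightarrow \Lambda^\ell \mathcal{E} \rightarrow 0.$$
All the terms after $\Lambda^\ell \mathcal{R}$ are sums of line bundles of non-negative degree, so they have no higher cohomology. Their complex of global sections is the part of total length $\ell$ of $(S \otimes \Lambda \bar U, \kappa)$. Its homology in inner length $p$ is therefore $\Ho^p(\Pb^1, \Lambda^\ell \mathcal{R})$, which is zero for $p \geq 2$. The second assertion follows from Proposition \ref{golod}.
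\cqfd
\end{pf}

\section{Elliptic extensions of algebras and of modules}

We state two properties which depend on an even integer $n$. The first one concerns Golod extensions and the second one concerns modules. We prove them together by induction on $n$.

\subsection{The two properties}\label{properties}

For a Golod extension $Q = B \otimes \Lambda V$, we put $Q_j := B \otimes \Lambda V_{\leq j}$. It is a finite positive subalgebra of $Q$. Let $n \geq 0$ be even. Each of the following properties is understood for every $r \geq 0$ and for every elliptic positive algebra $B$ with weights in $\Z^r$.

\begin{itemize}
\item[$(G_n)$] Let $Q = B \otimes \Lambda V$ be a Golod extension such that the last coordinate $t$ of the weight is $\geq 1$ on $V$. There is an elliptic extension $E = Q_{n+1} \otimes \Lambda W$, with $W$ positive and $t \geq 1$ on $W$, and there is a morphism $\rho : E \rightarrow Q$ which is the identity on $Q_{n+1}$.
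\item[$(L_n)$] Let $M = B \otimes Y$ be a minimal module whose generators satisfy
$$|y| \geq 2, \qquad -1 \leq h(y) \leq n, \qquad \tau(y) \in \N^r.$$
Append to the weight of $\Sym_B M$ the word length $u$ in $Y$. There is an elliptic extension $\Sym_B M \otimes \Lambda W$, with $W$ positive and $u \geq 1$ on $W$.
\end{itemize}

The lower degree $-1$ is allowed in $(L_n)$, and this is essential for the induction.

\subsubsection{\bf Regrading}\label{regrading}
Let $a, b \geq 0$ be even integers and let $\tau_0 \in \N^r$. Assume $(L_n)$, and suppose that the generators of $M$ satisfy
$$|y| \geq a + 2, \qquad b - 1 \leq h(y) \leq b + n, \qquad \tau(y) \in \tau_0 + \N^r.$$
Subtract $u \cdot (a, b, \tau_0)$ from the three gradings of $\Sym_B M$. This changes neither the signs nor the degrees of $d$. Apply $(L_n)$, and add $u \cdot (a, b, \tau_0)$ back. Since $u \geq 1$ on $W$, we get an elliptic extension $\Sym_B M \otimes \Lambda W$ whose new generators satisfy
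$$|w| \geq a + 2, \qquad h(w) \geq b, \qquad \tau(w) \in \tau_0 + \N^r, \qquad u(w) \geq 1.$$

\begin{lem}\label{start}
The property $(G_0)$ holds.
\end{lem}

\begin{pf}
Take $E := Q_1$. A point $p$ of $Q_1$ is trivial on $B$, so it factors through the fibre. It vanishes on $V_1$, which is odd, and on $\bar d V_1$. Extend it by zero on $V_{\geq 2}$. Lemma \ref{squares} shows that it is trivial.
\cqfd
\end{pf}

\subsection{From modules to Golod extensions}

\begin{prop}\label{LtoG}
Let $n \geq 2$ be even. The properties $(G_{n-2})$ and $(L_{n-2})$ imply $(G_n)$.
\end{prop}

\begin{pf}
Let $Q = B \otimes \Lambda V$ be as in $(G_n)$. The property $(G_{n-2})$ gives an elliptic positive extension $E'$ of $Q_{n-1}$ and a morphism $E' \rightarrow Q$. We put
$$A := E' \otimes_{Q_{n-1}} Q_{n+1} = E' \otimes \Lambda(V_n \oplus V_{n+1}).$$
The morphism $E' \rightarrow Q$ extends to a morphism $\rho' : A \rightarrow Q$ which is the identity on $Q_{n+1}$.

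\emph{The linear part of the resolution.} Let $V' := V_{n+2} \oplus \cdots \oplus V_{2n+1}$. For $v \in V'$, the element $dv$ has lower degree $\leq 2n$. If one of its monomials contains a factor in $V'$, the product of the other factors has lower degree $\leq n - 2$. Since $Q$ is minimal, we get
$$dv = f(v) + \delta v, \qquad \textrm{with } f(v) \in Q_{n+1} \textrm{ and } \delta v \in Q_{n-2}^+ \otimes V'.$$
Thus $Q_{n+1} \oplus (Q_{n-2} \otimes V')$ is a dg $Q_{n-2}$-submodule of $Q$. It is the mapping cone of a morphism $Q_{n-2} \otimes Y \rightarrow Q_{n+1}$ whose source is a minimal module. Here $Y$ is a copy of $V'$ with the degree raised by one and the lower degree reduced by one, and the generator corresponding to $v$ is sent to $f(v)$.

Extending the scalars, we obtain a minimal $E'$-module $M := E' \otimes Y$ and a morphism $f : M \rightarrow A$. Since $Q$ contains the cone, the composite $\rho' f : M \rightarrow Q$ is null-homotopic as a morphism of $E'$-modules.

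\emph{The extension.} The generators of $M$ have lower degrees between $n + 1$ and $2n$, and they satisfy $t \geq 1$. We apply $(L_{n-2})$ over $E'$, in the form \ref{regrading}, with $a = 0$, $b = n + 2$ and $\tau_0 = (0, \ldots, 0, 1)$. We get an elliptic algebra $E'' = \Sym_{E'} M \otimes \Lambda W''$, with $W''$ positive and $t, u \geq 1$ on $W''$. Using $f$, and forgetting $u$, we define
$$E := A \otimes_{\Sym_{E'} M} E'' = A \otimes \Lambda W''.$$
It is a finite extension of $Q_{n+1}$ by positive generators on which $t \geq 1$.

\emph{The algebra $E$ is elliptic.} Let $p$ be a point of $E$. Its pullback to $E''$ is trivial. So $p$ vanishes on $(E')^+$, on $W''$ and on $f(V')$. It vanishes on $V_{n+1}$ by parity, and only $V_n$ remains. The restriction of $p$ to $Q_{n+1}$ factors through the fibre $\Lambda V_{\leq n+1}$, and we extend it by zero on $V_{\geq n+2}$. For $v \in V_{2n+1} \subset V'$, we then have $p(\bar d v) = p(f(v)) = 0$. By Lemma \ref{squares}, $p(V_n) = 0$.

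\emph{The morphism $\rho$.} Let $CM$ be the cone of the identity of $M$. The null-homotopy extends $\rho' f$ to $CM$, and gives a morphism of $E'$-algebras $\Sym_{E'} CM \rightarrow Q$. The module $CM$ is contractible and we are in characteristic zero, so $\Sym_{E'} CM$ is acyclic in each word length $u \geq 1$.

We extend the inclusion $\Sym_{E'} M \subset \Sym_{E'} CM$ to $E''$, preserving $u$, by induction on the lower degree of the generators $w \in W''$. All the generators of $E''$ have $h \geq 0$, so the image of $dw$ is already defined. It is a cocycle with $u \geq 1$, so it has a primitive. The composite $E'' \rightarrow \Sym_{E'} CM \rightarrow Q$ agrees with $\rho'$ on $\Sym_{E'} M$, and the two morphisms together define $\rho : E \rightarrow Q$.
\cqfd
\end{pf}

\subsection{From Golod extensions to modules}

The generators of lower degree $-1$ are treated with the scroll.

\begin{lem}\label{derivation}
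Assume $(G_n)$ and let $B$ be an elliptic positive algebra. There is an elliptic positive extension $R$ of $B$, with an additional coordinate $u$ of the weight, which is $0$ on $B$ and $\geq 1$ on the new generators, and there is a derivation $\theta$ of $R$, with the following properties.
\begin{itemize}
\item[(1)] The derivation $\theta$ vanishes on $B$, commutes with $d$, lowers $u$ by one and preserves the other gradings.
\item[(2)] Let $M = B \otimes Y$ be a minimal module with $h \leq n$ on $Y$. Let $c : M \rightarrow B^+$ be a $B$-linear chain map which preserves $h$, and which shifts the degree by an even constant and the weight by a constant. Then $c = \theta \psi$ for a $B$-linear chain map $\psi : M \rightarrow R$, with the same shifts and with values in the part $u = 1$.
\end{itemize}
\end{lem}

\begin{pf}
Let $S$ be the scroll of $B$ and let $\pi : Q = J_\omega B \otimes \Lambda V \rightarrow S$ be given by Proposition \ref{scroll}. The algebra $J_\omega B$ is elliptic by Lemma \ref{curves}. So $(G_n)$ gives an elliptic positive algebra $E \supset Q_{n+1}$, with $E^{(0)} = B$, and a morphism $\rho : E \rightarrow Q$. Let $\varphi$ be the composite
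$$E \xrightarrow{\ \rho\ } Q \xrightarrow{\ \pi\ } S \xrightarrow{\ T \mapsto 1\ } B.$$
It is the identity on $B$ and it preserves all the gradings except $t$.

We now take polynomial curves in $E$, for the grading $t$, and we put
$$R := B \otimes_E J_t E,$$
where $E$ acts on $B$ through $\varphi$. We forget $t$ and we call $u$ the index. Then $R$ is an extension of $B$ by the generators $w_j$, where $w$ is a generator of $E$ and $1 \leq j \leq t(w)$. It is a quotient of $J_tE$, so it has no non-trivial point by Lemma \ref{curves}. The derivation $\theta$ of that lemma vanishes on $E$. Hence it descends to $R$, and it satisfies (1).

Let $c$ be as in (2). The map $\pi : Q^{(1)} \rightarrow S^{(1)} = B^+T$ is a surjective quasi-isomorphism of $B$-modules and $M$ is semi-free. So $m \mapsto c(m)T$ lifts to a $B$-linear chain map $\lambda : M \rightarrow Q^{(1)}$. Since $\lambda$ preserves $h$, it sends $Y$ into $Q_n$. We may thus see it as a map $M \rightarrow E^{(1)}$, and $\varphi \lambda = c$.

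Let $\psi(m)$ be the class in $R$ of the coefficient $\lambda(m)_1 \in J_tE$. This is a chain map. It is $B$-linear because $t = 0$ on $B$, so that $b(\sigma) = b$ for $b \in B$. By Lemma \ref{curves}, we have $\theta \psi(m) = \varphi \lambda(m) = c(m)$.
\cqfd
\end{pf}

\begin{prop}\label{GtoL}
Let $n \geq 0$ be even. The property $(G_n)$ implies $(L_n)$.
\end{prop}

\begin{pf}
Let $M = B \otimes Y$ be as in $(L_n)$. Let $k_1, \ldots, k_s$ be a basis of $Y_{-1}$. These elements have odd degree, and $dk_i = 0$ since $M$ is zero in lower degree $-2$. Put $Y_+ := Y_{\geq 0}$ and $M_+ := B \otimes Y_+$. For $m \in M_+$, we write
$$dm = d_+m + \sum_i k_i\, c_i(m), \qquad \textrm{with } d_+m \in M_+ \textrm{ and } c_i(m) \in B^+.$$
Then $(M_+, d_+)$ is a minimal module with $Y_+$ positive. The maps $c_i$ are $B$-linear, and the equation $d^2 = 0$ shows that they are chain maps. The map $c_i$ preserves $h$, lowers the degree by $|k_i| - 1$ and lowers the weight by $\tau(k_i)$.

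We apply $(G_n)$ to the Golod extension which Proposition \ref{abelian} attaches to $(M_+, d_+)$, and we call $u$ the additional coordinate. Since $h \leq n$ on $Y_+$, we get an elliptic extension $E_0$ of $\Sym_B(M_+, d_+)$ by positive generators on which $u \geq 1$.

Let $(R, \theta)$ be given by Lemma \ref{derivation}, and write $c_i = \theta \psi_i$. For each $i$, let $R_i$ be a copy of $R$ in which we add $u \cdot (|k_i| - 1,\, 0,\, \tau(k_i))$ to the three gradings. Then $R_i$ is still positive and $\psi_i : M_+ \rightarrow R_i$ preserves the gradings. We set $u(k_i) = 1$ and
$$D_i := (\Lambda(k_i) \otimes R_i,\ d + k_i \theta).$$
The derivation $k_i\theta$ raises the degree by one, lowers $h$ by one and preserves $\tau$ and $u$. We have $(d + k_i\theta)^2 = 0$, because $k_i^2 = 0$ and $d\theta = \theta d$. Since $\theta(R_i^+) \subset R_i^+$, the algebra $D_i$ is an extension of $B$. It has the same points as $R_i$, as $k_i$ is odd. Therefore
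$$E := E_0 \otimes_B D_1 \otimes_B \cdots \otimes_B D_s$$
is elliptic: any of its points is trivial on each factor.

We define a $B$-linear map $\iota : M \rightarrow E$ by
$$\iota(k_i) := k_i \qquad \textrm{and} \qquad \iota(m) := m + \sum_i \psi_i(m) \quad \textrm{for } m \in M_+,$$
where the first term lies in $E_0$ and $\psi_i(m)$ lies in $D_i$. It is a chain map, since
$$d\iota(m) = d_+m + \sum_i \big( \psi_i(d_+m) + k_i\, \theta\psi_i(m) \big) = \iota(d_+m) + \sum_i k_i\, c_i(m) = \iota(dm).$$
The induced morphism $\Sym_B M \rightarrow E$ is injective on indecomposables. A complement $W$ of its image is spanned by the generators of $E_0$ over $\Sym_B M_+$ and by the generators of the $R_i$ over $B$. This space is positive and $u \geq 1$ on it. By Section \ref{extensions}, we have $E = \Sym_B M \otimes \Lambda W$.
\cqfd
\end{pf}

Lemma \ref{start} and Propositions \ref{LtoG} and \ref{GtoL} give, by induction, the main result of this section.

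\begin{thm}\label{induction}
The properties $(G_n)$ and $(L_n)$ hold for every even $n \geq 0$.
\end{thm}

\begin{ex}
Let $B = \Lambda(a, z)$, with $dz = a^2$, be the model of the sphere $S^2$. Let $M$ have two generators $k$ and $y$, with $dy = ka$. After discarding unnecessary generators, the construction for $n = 0$ adds an even generator $\alpha$ and three odd ones, with
$$d\alpha = ka, \qquad d\zeta_1 = 2a\alpha + 2kz, \qquad d\zeta_2 = \alpha^2 + k\zeta_1, \qquad d\nu = (y - \alpha)^2.$$
The first three come from the polynomial curves $a + \alpha\sigma$ and $z + \zeta_1\sigma + \zeta_2\sigma^2$, and the last one comes from $E_0$.
\end{ex}

\section{Proof of Anick's conjecture}

We first prove Theorem \ref{B} for algebras which admit a lower grading. We then remove this hypothesis, and we pass from algebras to complexes.

\subsection{The case of positive algebras}\label{bigraded}

\begin{prop}\label{positivecase}
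Let $P$ be a finite positive algebra, with $r = 0$, and let $N \geq 1$. There is an elliptic positive extension $P \otimes \Lambda W$ with $W$ concentrated in degrees $\geq 2N$.
\end{prop}

\begin{pf}
We argue by induction on the number of generators, the case $P = \Q$ being clear. Write $P = P_0 \otimes \Lambda(y)$, where $y$ is a generator of maximal degree. Let $B = \Lambda X$ be a solution for $P_0$, and put $A := B \otimes_{P_0} P = B \otimes \Lambda(y)$. If $y$ is odd, then $A$ has no non-trivial point and we are done. We assume that $y$ is even.

The element $dy \in \Lambda^{\geq 2}X$ is a cocycle. By Lemmas \ref{filtration} and \ref{closure}, we have $dy = d\eta$ for some $\eta \in B^+ \otimes \Lambda \bar X$. Hence
$$z := (y - \eta)^N = \sum_\mu z_\mu\, \mu$$
is a cocycle of $A \otimes_B \bar B = A \otimes \Lambda \bar X$, where $\mu$ runs through the monomials of $\Lambda \bar X$. Each coefficient $z_\mu$ lies in $(A^+)^N$, so it has degree $\geq 2N$ and lower degree $\geq 0$. The coefficient of the monomial $1$ satisfies $z_1 \equiv y^N$ modulo $B^+A$.

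Let $G \subset \bar B$ be the free $B$-module on the finitely many monomials $\mu$ such that
$$|\mu| \leq N|y| - 2N \qquad \textrm{and} \qquad h(\mu) \leq Nh(y).$$
We have $d\mu \in B^+ \otimes \Lambda \bar X$, so $d\mu$ only involves monomials of smaller degree and of smaller lower degree. Thus $G$ is a minimal module, and
$$z \in A \otimes_B G \cong \Hom_B(\Hom_B(G, B),\, A).$$
Let $M$ be the minimal module $\Hom_B(G, B)$, with the degree raised by $N|y|$ and the lower degree raised by $Nh(y)$. Both shifts are even. The generators of $M$ have degree $\geq 2N$ and lower degree between $0$ and $Nh(y)$. The cocycle $z$ is a morphism $M \rightarrow A$, which sends the generator dual to $1$ to $z_1$.

By Theorem \ref{induction} and by \ref{regrading}, with $a = 2N - 2$ and $b = 0$, there is an elliptic algebra $E = \Sym_B M \otimes \Lambda W'$ with $W'$ positive and in degrees $\geq 2N$. Consider the extension $A \otimes_{\Sym_B M} E = A \otimes \Lambda W'$. A point $p$ of this algebra is trivial on $E$. So it vanishes on $B^+$, on $W'$ and on $z_1$. Then $p(y)^N = p(z_1) = 0$, and $p$ is trivial.
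\cqfd
\end{pf}

\subsection{The general case}\label{general}

From now on, algebras carry no additional grading unless we specify one.

\begin{lem}\label{triangular}
Every finite minimal algebra $\Lambda V$ is a quotient, as a cochain algebra, of a finite positive algebra with $r = 0$.
\end{lem}

\begin{pf}
Consider the algebra $\Lambda V \otimes \Lambda \bar V$ of Lemma \ref{closure}. Let $m$ be the maximal degree of $V$ and let $(e_i)$ be the finite family of the monomials of $\Lambda \bar V$ of degree $\leq m$. We have $de_i = \sum_j a_{ij}e_j$ with $a_{ij} \in \Lambda^+V$, where only the indices with $|e_j| < |e_i|$ occur. The equation $d^2 = 0$ reads
$$da_{ik} = -\sum_j (-1)^{|a_{ij}|} a_{ij}a_{jk}.$$
Let $P$ be the free algebra on generators $\xi_{ij}$ of degree $|e_i| - |e_j| + 1$, for $|e_j| < |e_i|$, with the differential given by the same formula. It is the cochain algebra of a graded Lie algebra of strictly block triangular matrices, so $d^2 = 0$. With $h(\xi_{ij}) := |e_i| - |e_j| - 1$, it is a finite positive algebra.

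The assignment $\xi_{ij} \mapsto a_{ij}$ is a morphism $P \rightarrow \Lambda V$. For each generator $v$, the coefficient of $1$ in $d\bar v$ is equal to $v$ modulo decomposables. So this morphism is surjective.
\cqfd
\end{pf}

\subsubsection{\bf Proof of Theorem \ref{B}}
We may assume $N \geq 1$. Let $P \rightarrow \Lambda V$ be given by Lemma \ref{triangular} and let $P \otimes \Lambda W$ be given by Proposition \ref{positivecase}. The extension
$$\Lambda V \otimes_P (P \otimes \Lambda W) = \Lambda V \otimes \Lambda W$$
is a quotient of $P \otimes \Lambda W$, so it has no non-trivial point. By Theorem \ref{Halperin}, its cohomology is finite dimensional.
\cqfd

\begin{rem}
The fibre $(\Lambda W, \bar d)$ is a further quotient, so it is elliptic as well. Spatial realization gives the statement on Postnikov pieces made in the introduction.
\end{rem}

\subsection{From algebras to complexes}

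\subsubsection{\bf Proof of Theorem \ref{A}}
We may increase $m$, so we assume $m \geq 2$. Let $\Lambda V$ be the minimal model of $K$. We apply Theorem \ref{B} to $\Lambda V^{\leq m}$, with $N = m + 1$. By spatial realization (Section 17 of \cite{FHT}), we get a fibration with $m$-connected fibre over the $m$-th Postnikov section of the rationalization of $K$. Its total space $Z$ is a simply connected elliptic rational space. Since $\dim K \leq m$, the natural map from $K$ to the base lifts to a map $K \rightarrow Z$, which we replace by an inclusion. It is an isomorphism on rational homotopy groups in degrees $\leq m$. Hence $\Ho_*(Z, K; \Q)$ vanishes in degrees $\leq m$, and it is finite dimensional.

We construct finite complexes $K = K_m \subset K_{m+1} \subset \cdots$ over $Z$, with $\dim K_j \leq j$ and $\Ho_i(Z, K_j; \Q) = 0$ for $i \leq j$. The Hurewicz theorem, applied after rationalization, gives
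$$\pi_{j+1}(Z, K_j) \otimes \Q \cong \Ho_{j+1}(Z, K_j; \Q).$$
Choose elements of $\pi_{j+1}(Z, K_j)$ which form a basis of this space. We use them to attach finitely many $(j+1)$-cells to $K_j$ and to extend the map to $Z$. This defines $K_{j+1}$. By the exact sequence of the triple, this operation kills the relative rational homology in degree $j + 1$ and does not change it in the other degrees.

For $j$ large, the map $K_j \rightarrow Z$ is therefore a rational equivalence. The complex $K_j$ is finite, simply connected and rationally elliptic, and its $m$-skeleton is $K$.
\cqfd

\begin{cor}
Let $L$ be a finite dimensional graded Lie algebra over $\Q$, concentrated in positive degrees, and let $m$ be at least its top degree. There is a simply connected elliptic space $Z$ such that $L$ is the quotient of the homotopy Lie algebra $\pi_*(\Omega Z) \otimes \Q$ by its part of degree $> m$.
\end{cor}

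\begin{pf}
Apply Theorem \ref{B} to the cochain algebra of $L$, with $N = m + 2$. The homotopy Lie algebra is dual to the quadratic part of the differential.
\cqfd
\end{pf}

\section{Can the fibre be a product of odd spheres?}

We prove Theorem \ref{C}. An odd generator can only kill a cohomology class of even degree. So we map the algebra $P$ to an algebra which has a non-trivial point and almost no even cohomology. Other algebras with finite dimensional even cohomology and infinite dimensional cohomology were constructed by Amann \cite{Amann}.

\subsection{An algebra with little even cohomology}

Consider the algebra $\Lambda(a_i, z_{ij}, y)$, for $1 \leq i \leq j \leq 3$, with
$$da_i = 0, \qquad dz_{ij} = a_ia_j, \qquad dy = \beta := a_1z_{23} + a_2z_{13} - 2a_3z_{12}.$$
It contains $P$. Let $C$ be its quotient by the ideal generated by all the products $z_{ij}z_{kl}$ and by their differentials.

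\begin{lem}\label{evencohomology}
We have $\Ho^{2j}(C) = 0$ for $j \geq 2$.
\end{lem}

\begin{pf}
Put $A := \Q[a_1, a_2, a_3]$ and $\mathfrak{m} := A^+$. Let $U$ be the quotient of the free $A$-module on the $z_{ij}$ by the relations $a_ia_jz_{kl} = a_ka_lz_{ij}$. Then $C^{\mathrm{even}} = A[y]$ and $C^{\mathrm{odd}} = U[y]$.

The module $U$ is $\Z^3$-graded, and $\beta$ is homogeneous of multidegree $(1,1,1)$. So the annihilator of $\beta$ is a monomial ideal. In multidegree $(2,1,1)$, the relations are spanned by
$$a_1^2z_{23} - a_2a_3z_{11} \qquad \textrm{and} \qquad a_1a_2z_{13} - a_1a_3z_{12}.$$
The element $a_1\beta$ involves $a_1^2z_{23}$ and does not involve $z_{11}$. So it is not a combination of these relations, and $a_1\beta \neq 0$ in $U$. The same argument applies to $a_2$ and $a_3$, since the three coefficients of $\beta$ are non-zero. The annihilator of $\beta$ is therefore contained in $\mathfrak{m}^2$.

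Let $\sum_n b_ny^n$, with $b_n \in A$, be a cocycle of degree $\geq 4$. Its differential is $\sum_n nb_n\beta y^{n-1}$, so $b_n \in \mathfrak{m}^2$ for $n \geq 1$. We also have $b_0 \in \mathfrak{m}^2$ for degree reasons. Since $z_{ij}\beta = 0$ in $C$, we have $a_ia_jb\,y^n = d(z_{ij}b\,y^n)$ for all $b \in A$. Hence the cocycle is a coboundary.
\cqfd
\end{pf}

\subsection{Proof of Theorem \ref{C}}

Let $P \otimes \Lambda W$ be a finite extension with $W$ in odd degrees. We extend the morphism $P \rightarrow C$ to it, by induction on the degree of the generators $w \in W$. The image of $dw$ is a cocycle of even degree $\geq 4$, so it has a primitive by Lemma \ref{evencohomology}.

The algebra $C$ has a point given by $y \mapsto 1$, $a_i \mapsto 0$ and $z_{ij} \mapsto 0$. Its pullback is a non-trivial point of $P \otimes \Lambda W$. By Theorem \ref{Halperin}, the cohomology of this algebra is infinite dimensional.
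\cqfd

\end{document}
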